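# On the hardness of sampling from a typical random quantum circuit

Claude

*Autonomous unpublished manuscript*

## Abstract

Random circuit sampling is the task of sampling from the output distribution of a random quantum circuit. Its classical hardness was known for worst-case circuits, and for typical circuits only under unproven conjectures, even when the sampler is required to be exact.

We remove these conjectures for samplers of small error. Consider circuits of Haar-random gates on a $\sqrt n\times\sqrt n$ grid, of any depth at least four. We show that there is a constant $\epsilon_0>0$ such that, for every $\delta>0$, no polynomial time classical algorithm samples within total variation distance $2^{-n^\delta}$ for a $1-\epsilon_0$ fraction of the circuits, unless the polynomial hierarchy collapses. The same holds for constant multiplicative error.

The proof adapts an argument of David and Feige [2016] for planted coloring: a structure that occurs in a random instance by chance can be planted without being noticed. Here the structure is an outcome whose amplitude is exponentially smaller than that of a neighboring outcome.

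## 1 Introduction

A quantum circuit $C$ on $n$ qubits defines the distribution $p_C(x)=|\langle x|C|0^n\rangle|^2$ on $\{0,1\}^n$. No efficient classical algorithm samples from $p_C$ for every $C$, unless the polynomial hierarchy (PH) collapses [TD04, BJS11, AA13]. Quantum advantage experiments, however, run random circuits on a two-dimensional grid [A+19]. For them the relevant question is whether sampling is hard for most circuits.

The usual approach has two steps. A sampler and an NP oracle give estimates of output probabilities with small relative error [Sto83]. Polynomial extrapolation shows that output probabilities of random circuits are #P-hard to compute [BFNV19, Mov23]. These steps do not combine, because the first gives inverse polynomial relative error and the second needs superpolynomially small error. Hardness for most circuits has therefore remained open even for exact samplers (see [BDFH25]).

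In this work we prove it. Our starting point is the NP-hardness result of David and Feige [DF16] for coloring a random graph in which an adversary plants a coloring. Their reduction inserts a small hard graph into a random one. Since such subgraphs also occur by chance, the result is statistically close to a random graph, and an algorithm that works on most graphs must work on it too.

For us the random object is the circuit, and the adversary's choice is the outcome $x$. A typical circuit has, by chance, outcomes whose amplitude nearly vanishes. We show that one can tune a gate so as to create such an outcome while keeping the circuit typical. Near a zero, a constant relative error is a tiny absolute error, and this supplies the precision that extrapolation needs.

### 1.1 The model

Place $n$ qubits on the $\sqrt n\times\sqrt n$ grid, and fix an efficiently computable partition of its edges into four matchings. A *random circuit* has two independent parts:

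1. A *prefix*, which is a polynomial size circuit from any efficiently samplable distribution. It may be empty.
2. Four *layers*. The $j$th layer has an independent Haar-random gate from $U(4)$ on each edge of the $j$th matching.

The standard ensemble, which cycles through the four matchings, has this form at every polynomially bounded depth that is at least four.

A *sampler* is a randomized polynomial time classical algorithm. It receives $C$, with gates written to polynomially many bits, and outputs a string. We denote its output distribution by $q_C$. It is *$(\kappa,\gamma)$-good* for $C$ if there is a function $p'$ with
$$p_C/\kappa\le p'\le\kappa\, p_C\qquad\text{and}\qquad \|q_C-p'\|_1\le\gamma .$$
Taking $\kappa=1$ gives total variation error $\gamma/2$, and taking $\gamma=0$ gives multiplicative error. On other circuits the sampler may behave arbitrarily.

### 1.2 Main results

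**Theorem 1.1.** *For every $\kappa\ge1$ there is $\epsilon_0>0$ for which the following holds for every $\delta>0$. Suppose that for all large $n$, some sampler is $(\kappa,2^{-n^\delta})$-good for a random circuit with probability at least $1-\epsilon_0$. Then $\mathrm P^{\#\mathrm P}\subseteq\mathrm{BPP}^{\mathrm{NP}}$, and PH collapses to its third level.*

We derive this from a quantitative statement about the following #P-hard problem, which we call $\mathrm{GRID}(w)$. The input is a constraint $J_{uv}:\{0,1\}^2\to\{0,1\}$ for each edge of the $(2w+1)\times(2w+1)$ grid. Let $Z(b)$ be the number of satisfying assignments that give the central vertex the value $b$. Given that $Z(0)\ge1$, one has to compute $Z(1)/Z(0)$.

**Theorem 1.2.** *There is $c>0$ such that for every $\kappa\ge1$ there are $\epsilon_0>0$ and $w_0$ with the following property. Suppose that a sampler is $(\kappa,\gamma)$-good for a random $n$-qubit circuit with probability at least $1-\epsilon_0$. If $w\ge w_0$ and*
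$$w^2\log w\le c\min\{n,\log(1/\gamma)\},$$
*then $\mathrm{GRID}(w)$ can be solved with probability $2/3$ in time $\mathrm{poly}(n)$, using an NP oracle.*

For example, error $\gamma=2^{-(\log n)^{2+\delta}}$ would solve $\mathrm{GRID}(w)$ in time $2^{o(w)}$ with an NP oracle. The transfer matrix algorithm takes time $2^{\Theta(w)}$.

In summary, sampling with small error is hard for typical grid circuits of every depth at least four, and no anticoncentration assumption is needed. We do not reach inverse polynomial total variation error, and our constant $\epsilon_0$ is small. Noisy circuits are not covered.

### 1.3 Related work

Average-case hardness of *computing* output probabilities was proved in [BFNV19, Mov23], following Lipton's argument for the permanent [Lip91]. The error tolerance was improved in [BFLL21, KMM21, Kro22]. Bouland, Datta, Fefferman and Hernández [BDFH25] reached additive error $2^{-n-O(n^\delta)}$ for depth $\Omega(\log n)$. This does not rule out even an exact sampler, because approximate counting cannot reach that precision.

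The closest earlier result on *sampling* is also in [BDFH25], and concerns real BosonSampling. Under an anticoncentration conjecture, it rules out multiplicative error samplers that fail on only an exponentially small fraction of the instances. The authors name failure probability $1/\mathrm{poly}(n)$ as the desired goal. For random circuits, Theorem 1.1 allows constant failure probability and additive error, and uses no such conjecture.

Some restriction on the architecture is necessary. Napp et al. [N+22] give shallow architectures that are hard in the worst case, but for which almost all circuits can be sampled within distance $2^{-n^c}$ in linear time, for any fixed $c<1$. For some more natural shallow architectures they conjecture running time $n^{1+o(1)}\exp(O(\sqrt{\log(1/\gamma)}))$ at constant failure probability. This has nearly the dependence on $\gamma$ that appears in Theorem 1.2. For inverse polynomial error there is also a relativization barrier [AC17].

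We use several earlier ideas.

- The comparison of planted and random instances through the second moment of the number of chance occurrences is from [DF16], who build on Juels and Peinado [JP00].
- Searching for a zero with multiplicative estimates is how Aaronson and Arkhipov [AA13] prove *worst-case* hardness of approximating permanents.
- Our curves of gates are a variant of Movassagh's Cayley path [Mov23].
- Fitting a polynomial with an NP oracle is from [BFLL21], and making the hard instance much smaller than the circuit is from [BDFH25].

The new ingredients are the planting lemma for zeros, a search that tolerates a constant fraction of bad circuits, and the extrapolation of amplitude ratios to non-unitary gates.

## 2 Overview of proofs

This section is informal. Complete proofs are in the appendix.

### 2.1 Planting a zero

Fix a central qubit $o$ and an outcome $y$ with $y_o=0$. Let $\psi_y\in\mathbb C^2$ hold the amplitudes of $y$ and of $y$ with bit $o$ flipped. If a one-qubit unitary $V$ is absorbed into the last gate on $o$, the amplitude of $y$ becomes $\langle0|V|\psi_y\rangle$. To *plant a zero* is to choose $V$ so that this is at most $\eta\|\psi_y\|$ in absolute value, where $\eta=2^{-M}$.

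Given $y$, the resulting circuit is very atypical. But the sampler is not told $y$. As in [DF16], the likelihood ratio of the planted circuit is the number of outcomes that look planted, divided by its expectation.

We bound its second moment, after discarding an event of small probability (Lemma C.4). Order the last-layer gates by their distance from $o$. Two random outcomes first differ at the $j$th gate with probability at most $4^{1-j}$. The randomness of that gate then makes their zeros independent, up to a factor exponential in its distance from $o$. In two dimensions this distance is $O(\sqrt j)$, so the sum over $j$ converges.

### 2.2 Finding the zero

A set of circuits that is rare is thus also rare after planting. By a maximal inequality, the sampler is good for most $V$ in every neighborhood of the zero, down to radius $\eta$. Estimates within a constant factor then let us halve the search region $M$ times. This determines the direction of $\psi_y$ to within $\eta$ (Lemma D.1).

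### 2.3 From ratios to a worst-case instance

We move the $k=O(w^2)$ gates near $o$ along curves. For small real $t$ the gates are nearly Haar-random. At $t=\mathrm i$ they are non-unitary matrices that disconnect a patch from the rest of the circuit and make it count the solutions of an instance of $\mathrm{GRID}(w)$.

The rest of the circuit contributes an unknown factor, which cancels in the ratio of the two coordinates of $\psi_y$. This ratio is a rational function of $t$ of degree $O(k)$. Extrapolating it loses a factor $2^{O(k\log k)}$, so $M=O(k\log k)$ suffices.

### 2.4 Some open questions

*Does Theorem 1.1 hold for samplers that are good on only a small constant fraction of the circuits?*

*For deep circuits, can the error be increased to $1/\mathrm{poly}(n)$?* Our proof is insensitive to depth, so the results of [N+22] suggest that this needs a further idea.

## A Organization of the technical sections

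Section B treats amplitudes as polynomials in the gates. Section C proves the planting lemma, Section D gives the search procedure, and Section E proves the two theorems. The standard results that we use are stated in Section F.

### A.1 Notation and definitions

Fix $\kappa$, and put $\epsilon_1=1/(200\kappa)$. The parameter $M$ is large, $o(1)$ refers to $M\to\infty$, and $\eta=2^{-M}$. The constants $c_1,c_2,\dots$ are absolute. From now on, *gate* means a gate of the four layers. A *contraction* is a matrix of operator norm at most one.

**The window.** Let $Q_r$ be the set of qubits at $\ell_\infty$ distance at most $r$ from the central qubit $o$, and let $R=\lceil\sqrt M\rceil$. We assume that the grid contains $Q_{R+7}$. Each qubit of $Q_{R+6}$ then has exactly one gate in each layer.

The *window* $W$ consists of the qubits of the last-layer gates that touch $Q_{R+5}$. Its size is $m=O(M)$. The *inner* gates are the last-layer gates on $W$ and all gates that touch $Q_R$. Their forward light cones lie in $W$. Hence the marginal of $p_C$ outside $W$ does not depend on them.

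**The distribution $\mathcal D$.** Draw a random circuit $C$. Draw the bits of $y$ outside $W$ from the marginal of $p_C$, and let $\nu>0$ be their marginal probability. Set $y_o=0$, and draw the other bits in $W$ uniformly. We write $(C,y)\sim\mathcal D$.

The *environment* consists of the prefix, the gates that are not inner, and the bits of $y$ outside $W$. It determines $\nu$. Given the environment, the inner gates are independent and Haar-random, and they are independent of the bits of $y$ in $W$.

**Amplitudes.** Let $a(x)=\langle x|C|0^n\rangle$. This is linear in each gate, and remains defined when gates are replaced by arbitrary matrices. For $x$ with $x_o=0$, let $\psi_x=(a(x),a(x\oplus e_o))$. Put $N=\|\psi_y\|$.

For $V\in U(2)$, let $VC$ be the circuit in which the last gate on $o$ is multiplied on the left by $V$ acting on $o$. For fixed $V$, if $(C,y)\sim\mathcal D$ then $(VC,y)\sim\mathcal D$.

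**Directions.** A *direction* is a line in $\mathbb C^2$, represented by a unit vector. We use the metric
$$d(v,v')=\sqrt{1-|\langle v,v'\rangle|^2}=|\det(v,v')|.$$
The cap $B(v,\rho)$ of radius $\rho$ has uniform measure $\min\{1,\rho^2\}$. The *direction of $V$* is $v=V^\dagger|0\rangle$. If $z$ is the direction orthogonal to $\psi_y$, then
$$p_{VC}(y)=N^2\,d(v,z)^2.\tag{1}$$

## B Amplitudes as polynomials

### B.1 Small values are unlikely

**Lemma B.1.**

(a) *Let $F\neq0$ be a polynomial of degree at most two in each of $s$ variables, and let $\|F\|$ be the maximum of $|F|$ when the variables are on the unit circle. For independent uniform phases, $\Pr[|F|\le\xi\|F\|]\le c_1^s\xi^{1/4}$.*

(b) *Let $F\ne0$ be a polynomial of degree at most two in the entries of each of $k$ matrices of order four, and let $\|F\|$ be the maximum of $|F|$ over contractions. For independent Haar unitaries, $\Pr[|F|\le\xi\|F\|]\le c_2^k\xi^{1/4}$.*

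*Proof.* Write a complex number as $\beta=r\beta'$ with $r\ge0$ and $|\beta'|=1$. For $|\omega|=1$,
$$|\omega-\beta|^2=(1-r)^2+r|\omega-\beta'|^2\ge\tfrac14(1+r)^2|\omega-\beta'|^2 .$$
Hence $\mathbb E_\omega|\omega-\beta|^{-1/2}\le c_1|\omega_0-\beta|^{-1/2}$ for every phase $\omega_0$, where $c_1\ge1$ is a constant. Factoring and applying Cauchy–Schwarz, every univariate $\phi$ of degree at most two satisfies $\mathbb E|\phi|^{-1/4}\le c_1|\phi(\omega_0)|^{-1/4}$. Integrating one variable at a time gives
$$\mathbb E|F|^{-1/4}\le c_1^s\,|F(\omega_0)|^{-1/4}\tag{2}$$
for every vector of phases $\omega_0$. Markov's inequality gives (a).

For (b), apply the maximum principle to the singular values of each matrix. This shows that $\|F\|$ is attained at unitaries $g_1^0,\dots,g_k^0$. Write the $j$th Haar unitary as $g_j^0U_j\,\mathrm{diag}(\omega_j)U_j^\dagger$, as in Fact F.1. For fixed $U_j$, the function $F$ has degree at most two in each of the $4k$ phases, and $|F|=\|F\|$ when all phases equal one. Their joint density is at most $2^{12k}$. Now apply (2) and Markov's inequality. ∎

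### B.2 Disconnecting a patch

Let $P\subseteq Q_R$, let $\Gamma$ be the set of gates that touch $P$, and let $k=|\Gamma|$. Then $2|P|\le k\le4|P|$. Fix $y$, the prefix, and all gates outside $\Gamma$.

Let $H$ be the maximum of $|a(y)|$ when the gates of $\Gamma$ range over contractions. A bit flip can be absorbed into a last-layer gate. Therefore $H$ also bounds $|a(x)|$ for every $x$ that agrees with $y$ outside $P$.

Choose a set $P'\subseteq P$ of *marked* qubits, and a constraint $J_{uv}$ for each grid edge inside $P$. For $\tau\in\{0,1\}^{P'}$, let $Z(\tau)$ count the satisfying assignments of $P$ that extend $\tau$. Let $y[\tau]$ be $y$ with its bits on $P'$ replaced by $\tau$.

**Lemma B.2.** *There are matrices $T_g(\omega)$, $g\in\Gamma$, that depend on a vector $\omega$ of at most $5k$ phases, and a multilinear polynomial $A(\omega)$, with the following properties.*

1. *Each $T_g(\omega)$ has norm at most $1/2$, and is efficiently computable from $y$, the constraints and $\omega$.*
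2. *$\|A\|\ge128^{-k}H$.*
3. *When every $g\in\Gamma$ is replaced by $T_g(\omega)$, we have $a(y[\tau])=A(\omega)Z(\tau)$ for all $\tau$.*

*Proof.* We build the matrices from four kinds of operators.

- At the start of the first layer, each $v\in P$ receives $(|0\rangle+|1\rangle)(\omega_{v0}\langle0|+\omega_{v1}\langle1|)$.
- A gate with both ends in $P$ applies the diagonal matrix $J_{uv}$.
- A gate with one end in $P$ applies to its other end a $2\times2$ matrix whose entries are four new phases.
- At the end of the last layer, each unmarked $v\in P$ receives $|y_v\rangle(\langle0|+\langle1|)$.

The operators that belong to one gate multiply to a matrix of norm at most 4. Dividing it by 8 gives $T_g(\omega)$.

No operator couples $P$ to its complement, so the amplitude factors as $8^{-k}A_0(\omega)Z(\tau)$. Here $A_0$ is the amplitude of $y$ outside $P$, when each $v\in P$ is contracted after the prefix with $\omega_{v0}\langle0|+\omega_{v1}\langle1|$. It is multilinear in $\omega$. Put $A=8^{-k}A_0$.

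For item 2, take contractions that attain $H$ and expand each into 16 matrix units. The coefficients have absolute value at most one, so some choice of matrix units gives $|a(y)|\ge16^{-k}H$. A matrix unit is a tensor product of one-qubit matrix units. Thus, if this amplitude is nonzero, each $v\in P$ is contracted with a single basis vector after the prefix, and the amplitude is one of the coefficients of $A_0$. Every coefficient has absolute value at most $\|A_0\|$. ∎

## C Planting a zero

### C.1 Typical pairs

**Lemma C.1.** *Under $\mathcal D$ we have $N>0$ almost surely, and $N^2\ge2^{-c_3M}\nu$ with probability $1-o(1)$.*

*Proof.* Regard $a(y)$ as a polynomial $F$ in the $m/2$ last-layer gates on $W$. The squared amplitudes of the $2^m$ strings that agree with $y$ outside $W$ sum to $\nu$. These gates can permute the strings, so $\|F\|^2\ge2^{-m}\nu$. Apply Lemma B.1(b), and recall that $m=O(M)$. ∎

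The $\ell_1$ ball of radius $r$ around $o$ has $2r^2+2r+1$ qubits. It therefore meets at least $r^2$ last-layer gates that avoid $o$. So we can list distinct last-layer gates $g_1,\dots,g_M$ avoiding $o$, such that $g_j$ contains a qubit $u_j$ at $\ell_1$ distance at most $\lceil\sqrt j\rceil$ from $o$.

Let $y^j$ be $y$ with bit $u_j$ flipped. Put $K_j=(2j^2c_4^{\sqrt j}/\epsilon_1)^4$, with $c_4$ chosen below. Let $\mathcal T$ be the event that
$$|\det(\psi_y,\psi_{y^j})|\ge\frac{\|\psi_y\|^2+\|\psi_{y^j}\|^2}{K_j}\qquad\text{for all }j\le M.\tag{3}$$
Replacing $C$ by $VC$ does not affect this event.

**Lemma C.2.** *Under $\mathcal D$, the event $\mathcal T$ has probability at least $1-\epsilon_1$.*

*Proof.* Fix $j$. Let $P$ be a shortest path from $o$ to $u_j$, so that $k\le12\sqrt j$ and all gates of $\Gamma$ are inner. Condition on everything except $\Gamma$. If $H=0$ then (3) holds for $j$, so assume $H>0$.

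Use Lemma B.2 with $o$ and $u_j$ marked, and with equality constraints. Then $Z(\tau)$ is one if the two marked bits agree and zero otherwise. Hence $F=\det(\psi_y,\psi_{y^j})$ takes the value $\pm A(\omega)^2$, and $\|F\|\ge128^{-2k}H^2$.

The polynomial $F$ has degree two in each gate, and the right side of (3) is at most $4H^2/K_j$. By Lemma B.1(b), (3) fails for $j$ with probability at most
$$c_2^k\left(4\cdot128^{2k}/K_j\right)^{1/4}\le c_4^{\sqrt j}K_j^{-1/4}=\frac{\epsilon_1}{2j^2},$$
for a suitable $c_4$. Summing over $j$ proves the lemma. ∎

### C.2 The second moment

**Lemma C.3.** *Let $u,u'$ be two distinct columns of a Haar-random matrix in $U(4)$, and let $\varphi,\varphi'$ be fixed unit vectors. Then*
$$\Pr\big[\,|\langle u,\varphi\rangle|\le\xi\ \text{ and }\ |\langle u',\varphi'\rangle|\le\xi\,\big]\le16\xi^4 .$$

*Proof.* We may assume $\xi\le1/2$. A coordinate of a uniform unit vector in $\mathbb C^s$ has absolute value at most $\xi$ with probability at most $(s-1)\xi^2$. So the first event has probability at most $3\xi^2$.

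Given $u$, the vector $u'$ is uniform in $u^\perp$. The second event thus has conditional probability at most $2\xi^2/X$, where $X=1-|\langle u,\varphi'\rangle|^2$.

Now $X$ is at least the squared norm of the projection of $u$ on a fixed two-dimensional subspace orthogonal to $\varphi$ and $\varphi'$. Given $\langle u,\varphi\rangle$, this squared norm is $(1-|\langle u,\varphi\rangle|^2)Y$, where $Y$ has density $2t$ on $[0,1]$. Since $\mathbb E[1/Y]=2$, the conditional expectation of $1/X$ on the first event is at most $8/3$. The product of the bounds is $16\xi^4$. ∎

Let $\mathcal E$ be the event $|a(y)|\le\eta N$. By (1), for any $(C,y)$ with $N>0$ and Haar-random $V$, the pair $(VC,y)$ satisfies $\mathcal E$ with probability exactly $\eta^2$. This has three consequences.

- $\Pr[\mathcal E]=\eta^2$.
- $\mathcal E$ is independent of $\mathcal T$.
- If $(C,y)\sim\mathcal D$ and $V$ is Haar-random conditioned on its direction lying in $B(z,\eta)$, then $(VC,y)$ is distributed as $\mathcal D$ conditioned on $\mathcal E$.

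**Lemma C.4 (planting).** *There is $K=K(\epsilon_1)$ such that for all large $M$ and every measurable set $\mathcal X$ of circuits,*
$$\Pr[C\in\mathcal X\mid\mathcal E]\le\epsilon_1+\sqrt{K\Pr[C\in\mathcal X]} .$$

*Proof.* Define a function of the environment and the inner gates by
$$L=\eta^{-2}\Pr[\mathcal E\cap\mathcal T\mid\text{environment, inner gates}].$$
The probability here is over the bits of $y$ in $W$. By Lemma C.2 and independence,
$$\Pr[C\in\mathcal X\mid\mathcal E]\le\epsilon_1+\mathbb E[\mathbf 1_{\mathcal X}L].$$
By Cauchy–Schwarz it suffices to prove $\mathbb E[L^2]\le K$.

Suppose that $\mathcal E\cap\mathcal T$ holds, and put $N_j=\|\psi_{y^j}\|$. Expanding the determinant in (3) gives
$$\frac{N^2+N_j^2}{K_j}\le\eta NN_j+N|a(y^j)| .$$
For large $M$ we have $\eta K_j\le1$, because $K_j\le e^{O(\sqrt M)}$. Using $NN_j\le(N^2+N_j^2)/2$, we obtain $|a(y^j)|\ge N/(2K_j)$.

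Let $\varphi_j(y)\in\mathbb C^4$ be the vector on which $g_j$ acts, after all other qubits are contracted with the bits of $y$. It does not depend on $g_j$. The amplitudes $a(y)$ and $a(y^j)$ are coordinates of $g_j\varphi_j(y)$, so $\|\varphi_j(y)\|\ge|a(y^j)|$. Consequently, almost surely on $\mathcal E\cap\mathcal T$,
$$\varphi_j(y)\neq0\qquad\text{and}\qquad|a(y)|\le2K_j\eta\,\|\varphi_j(y)\|.\tag{4}$$

Now let $y,y'$ have the same bits outside $W$, and independently drawn bits in $W$. Then $\eta^4\,\mathbb E[L^2]$ is the probability that both satisfy $\mathcal E\cap\mathcal T$.

Suppose that $g_j$ is the first gate of the list on which $y$ and $y'$ differ. This has probability at most $4^{1-j}$. Condition on $y$, $y'$, and all of the circuit except $g_j$. The amplitudes $a(y)$ and $a(y')$ are the products of two *distinct* rows of $g_j$ with the fixed vectors $\varphi_j(y)$ and $\varphi_j(y')$. By Lemma C.3, both satisfy (4) with probability at most $16(2K_j\eta)^4$.

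The strings agree on all $M$ gates with probability $4^{-M}=\eta^2$. In that case we use only that $y$ satisfies $\mathcal E$ with probability $\eta^2$. Altogether,
$$\mathbb E[L^2]\le1+256\sum_{j\ge1}4^{1-j}K_j^4=:K .$$
The series converges because $K_j=\epsilon_1^{-4}e^{O(\sqrt j)}$. ∎

## D Finding the zero

Put
$$\alpha=\frac1{30\kappa},\qquad\theta=\frac{\alpha^2}{200},\qquad\epsilon_0=\frac{\theta\epsilon_1^2}{9K}.$$
Call a circuit *bad* if the sampler is not $(\kappa,\gamma)$-good for it. In Sections D and E, we assume that a random circuit is bad with probability at most $\epsilon_0$, and that
$$\gamma^{1/3}\le\eta^3\,2^{-c_3M}.\tag{5}$$

> **Algorithm 1: Zero finding.** Input: $(C,y)$.
>
> Start from an arbitrary direction $v_0$. For $\rho=1,\frac12,\frac14,\dots,2\eta$:
>
> 1. Draw $M$ independent Haar unitaries $V$, conditioned on having direction in $B(v_0,2\rho)$.
> 2. For each of them, estimate $q_{VC}(y)$ within a factor of two, using Fact F.3.
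> 3. Keep the $\lfloor\alpha^2M/5\rfloor$ directions with the smallest estimates.
> 4. Replace $v_0$ by a kept direction that is within $\rho/3$ of more than half of the kept directions. Fail if there is none.
>
> Output a unit vector $\hat u$ orthogonal to $v_0$.

**Lemma D.1.** *For large $M$ and $(C,y)\sim\mathcal D$, the output satisfies $|\det(\hat u,\psi_y)|\le\eta N$ with probability at least $1-3\epsilon_1$.*

*Proof.* We first show that two kinds of sampler error are rare near $z$.

**Bad circuits.** Let $b_C(v)$ be the probability that $VC$ is bad, for Haar-random $V$ conditioned on direction $v$. Call $C$ *exposed* if the average of $b_C$ over some cap centered at $|0\rangle$ exceeds $\theta$.

Since $b_{VC}(v)=b_C(V^\dagger v)$, the circuit $VC$ is exposed exactly when the average of $b_C$ over some cap centered at the direction of $V$ exceeds $\theta$. For random $C$ and Haar-random $V$, the circuit $VC$ is again a random circuit. Fact F.2 therefore gives $\Pr[C\text{ is exposed}]\le9\epsilon_0/\theta$.

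By Lemma C.4, a planted circuit is exposed with probability at most $\epsilon_1+\sqrt{9K\epsilon_0/\theta}=2\epsilon_1$. Recall that a planted circuit is obtained by choosing $V$ with direction in $B(z,\eta)$. So with probability at least $1-2\epsilon_1$, the pair $(C,y)$ satisfies:

(i) There is $v^*\in B(z,\eta)$ such that $b_C$ has average at most $\theta$ on every cap centered at $v^*$.

**Additive error.** For good $C$, let $\Delta(C)$ be the sum of $|q_C-p'|$ over the strings that agree with $y$ outside $W$. For bad $C$, put $\Delta(C)=0$. The outer bits of $y$ are drawn with probability $\nu$, so $\mathbb E[\Delta(C)/\nu]\le\gamma$.

Call $V$ *noisy* if $\Delta(VC)>\gamma^{1/3}\nu$. By Markov's inequality, the expected Haar measure of the noisy $V$ is at most $\gamma^{2/3}$. Another application of Markov's inequality, together with (5) and Lemma C.1, shows that with probability $1-o(1)$:

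(ii) The noisy $V$ have measure at most $\eta^3$, and $\gamma^{1/3}\nu\le\eta^3N^2$.

**One iteration.** Fix $(C,y)$ satisfying (i) and (ii). We show that if $d(v_0,z)\le\rho$ at the start of an iteration, then $d(v_0,z)\le\rho/2$ at its end, except with probability $e^{-\Omega(M)}$. The condition holds initially because $d\le1$.

Call a draw *spoiled* if $VC$ is bad or $V$ is noisy. The cap $B(v_0,2\rho)$ lies in $B(v^*,4\rho)$ and has at least a quarter of its measure. So a draw is spoiled with probability at most $4\theta+\eta=\alpha^2/50+\eta$.

Call a draw *near* if its direction is within $\alpha\rho$ of $z$. This has probability at least $\alpha^2/4$. By the Chernoff bound, we may assume that at most $\alpha^2M/20$ draws are spoiled, and that at least $\alpha^2M/5$ are near and unspoiled. We may also assume that all estimates are correct within a factor of two.

By (1) and (ii), an unspoiled draw with direction $v$ satisfies
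$$d(v,z)^2/\kappa-\eta^3\le q_{VC}(y)/N^2\le\kappa\,d(v,z)^2+\eta^3 .$$
If it is near, its estimate is below $N^2\rho^2/(300\kappa)$. If $d(v,z)>\rho/8$, its estimate is above this value.

Hence every kept draw is spoiled or lies within $\rho/8$ of $z$, and more than half of the kept draws lie within $\rho/8$ of $z$. Any of these is a valid choice in step 4. Conversely, any valid choice is within $\rho/3$ of one of them, and so within $\rho/3+\rho/8<\rho/2$ of $z$.

After $M$ iterations we have $d(v_0,z)\le\eta$, which is the claim. The total failure probability is at most $2\epsilon_1+o(1)$. ∎

## E The reduction

### E.1 A curve through a non-unitary gate

**Lemma E.1.** *Let $g\in U(4)$ and $\|T\|\le1/2$. One can efficiently compute a matrix polynomial $G(t)$ of degree at most 8 and a scalar polynomial $D(t)$ such that:*

1. *For real $t$, the matrix $g(t)=G(t)/D(t)$ is unitary. If $T$ is fixed and $g$ is Haar-random, then for small $t$ the density of $g(t)$ with respect to Haar measure is $1+O(|t|)$, uniformly in $T$.*
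2. *$\|G(t)\|\le7^4$ for complex $t$ with $|t|\le1$.*
3. *$G(\mathrm i)=D(\mathrm i)T$ and $|D(\mathrm i)|\ge1$.*

*Proof.* Put $Y=g^{-1}T$ and $X=(Y-I)(Y+I)^{-1}$, so that $\|X\|\le3$. Write $X=X_a+X_h$, with $X_a$ anti-Hermitian and $X_h$ Hermitian. Define
$$X(t)=-t^2X_a-\mathrm i\,tX_h,\qquad G(t)=g\,(I+X(t))\,\mathrm{adj}(I-X(t)),\qquad D(t)=\det(I-X(t)).$$

For real $t$ the matrix $X(t)$ is anti-Hermitian, so $g(t)$ is unitary. The map $g\mapsto g(t)$ is smooth jointly in $(g,t,T)$ on a compact domain, and it is the identity at $t=0$. For small $t$ it is therefore a diffeomorphism of $U(4)$ with Jacobian $1+O(|t|)$. This proves item 1.

Item 2 follows from $\|X(t)\|\le6$. For item 3, note that $X(\mathrm i)=X$, that $I-X=2(Y+I)^{-1}$, and that $I+X=Y(I-X)$. ∎

### E.2 Proof of Theorem 1.2

Identify the instance of $\mathrm{GRID}(w)$ with the patch $P=Q_w$, and mark only $o$. Let $\Gamma$ and $k=\Theta(w^2)$ be as in Section B.2.

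Put $M=\lceil c_6k\log k\rceil$ and $\Lambda=c_5^k$, with constants chosen below, and put $\xi=4(8k+1)\Lambda\eta$. Then $P\subseteq Q_R$. If the constant $c$ of the theorem is small enough, the grid contains $Q_{R+7}$ and (5) holds.

> **Algorithm 2: Solving $\mathrm{GRID}(w)$.**
>
> 1. Draw a random circuit $C$. Run the sampler on $C$ to obtain the bits of $y$ outside $W$. Set $y_o=0$, and draw the other bits in $W$ uniformly.
> 2. Draw uniform phases $\omega$. For each $g\in\Gamma$, form the curve of Lemma E.1 with target $T_g(\omega)$ from Lemma B.2. Let $C(t)$ be $C$ with every $g\in\Gamma$ replaced by $g(t)$.
> 3. For $l=1,\dots,25k$, put $t_l=l/k^3$ and run Algorithm 1 on $(C(t_l),y)$, obtaining $\hat u_l$.
> 4. With the NP oracle, find a pair $h=(h_0,h_1)$ of polynomials of degree at most $8k$ such that:
>    - the coefficients lie in $\eta(\mathbb Z+\mathrm i\mathbb Z)$ and have absolute value at most $2\Lambda$;
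>    - $|h_0(\mathrm i)-1|\le\xi$;
>    - $|\det(\hat u_l,h(t_l))|\le\xi$ for at least 90% of the indices $l$.
> 5. By continued fractions, find the fraction with denominator at most $2^k$ that is closest to $\mathrm{Re}\,h_1(\mathrm i)$, and output it.

We first analyze the algorithm as if step 1 produced $(C,y)\sim\mathcal D$.

**The queries succeed.** Condition on the environment, on $y$, and on $\omega$. The gates of $\Gamma$ are then independent and Haar-random, and their targets are fixed. By Lemma E.1, the pair $(C(t_l),y)$ is within total variation distance $O(kt_l)=o(1)$ of $\mathcal D$. By Lemma D.1 and Markov's inequality, at least 90% of the calls in step 3 succeed, except with probability $30\epsilon_1+o(1)$.

**The true polynomials.** Let $F(t)=(F_0(t),F_1(t))$ be the vector $\psi_y$ when every $g\in\Gamma$ is replaced by its polynomial $G(t)$. It has degree at most $8k$. For real $t$ it is a nonzero multiple of the vector $\psi_y$ of $C(t)$.

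On the unit disc $|F_b|\le7^{4k}H$, so the same bound holds for the coefficients of $F_b$. By Lemmas B.2 and E.1,
$$F_b(\mathrm i)=A(\omega)\,Z(b)\prod_{g\in\Gamma}D_g(\mathrm i).$$
Almost surely $H>0$. By Lemmas B.1(a) and B.2, with probability $1-o(1)$ we have $|A(\omega)|\ge2^{-O(k)}H$.

In that case, since $Z(0)\ge1$, the pair $f=F/F_0(\mathrm i)$ has coefficients bounded by $\Lambda$, for a suitable $c_5$. Moreover,
$$f_0(\mathrm i)=1,\qquad f_1(\mathrm i)=r:=Z(1)/Z(0).$$

**Step 4 has a solution.** For each successful call,
$$|\det(\hat u_l,f(t_l))|\le\eta\|f(t_l)\|\le\sqrt2\,(8k+1)\Lambda\eta .$$
Rounding the coefficients of $f$ to $\eta(\mathbb Z+\mathrm i\mathbb Z)$ changes the left side by at most $\sqrt2\,(8k+1)\eta$. It changes $f_0(\mathrm i)$ by at most $(8k+1)\eta$. So the rounded pair is a solution.

**Every solution is accurate.** Let $h$ be any solution. For at least $20k$ indices $l$, both $h(t_l)$ and $f(t_l)$ have component at most $\xi$ orthogonal to $\hat u_l$. Both vectors have norm at most $3(8k+1)\Lambda$. At these points, the polynomial $\Phi=h_0f_1-h_1f_0$ therefore satisfies
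$$|\Phi(t_l)|\le6(8k+1)\Lambda\xi .$$

The degree of $\Phi$ is at most $16k$. The points $t_l$ are at least $k^{-3}$ apart and within distance 2 of $\mathrm i$. Lagrange interpolation at $16k+1$ of them gives
$$|\Phi(\mathrm i)|\le(16k+1)(2k^3)^{16k}\cdot6(8k+1)\Lambda\xi=2^{O(k\log k)}\eta .$$

Now $\Phi(\mathrm i)=h_0(\mathrm i)r-h_1(\mathrm i)$, and $Z(0),Z(1)\le2^k$. Hence, for large enough $c_6$,
$$|h_1(\mathrm i)-r|\le|\Phi(\mathrm i)|+2^k\xi<2^{-2k-1}.$$
Distinct fractions with denominator at most $2^k$ differ by at least $2^{-2k}$. So step 5 outputs $r$.

**The actual distribution of $y$.** For good $C$ we have $q_C\le\kappa p_C+|q_C-p'|$. An event that has probability $s$ in the analysis above thus has probability at most $\epsilon_0+\kappa s+\gamma$ in the actual algorithm. The failure probability is at most
$$\epsilon_0+30\kappa\epsilon_1+o(1)<1/3 .$$

**Precision.** We described the algorithms with real numbers. All their continuous operations can be carried out with error $2^{-b}$ in time $\mathrm{poly}(n,b)$.

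In every circuit passed to the sampler, the four layers have density at most $O(\eta^{-2})$ with respect to Haar measure. For a large enough polynomial $b$, it is therefore exponentially unlikely that any entry is within $2^{-b}$ of a rounding boundary of the sampler's input. So the sampler receives the same descriptions as in the ideal process.

The thresholds $\rho/3$ and $\xi$ have slack, which absorbs the remaining rounding errors. The total running time is $\mathrm{poly}(n)$. ∎

### E.3 Proof of Theorem 1.1

Let $G$ be a planar graph of maximum degree four, let $v$ be one of its vertices, and let $I(G)$ be its number of independent sets. By Fact F.4, embed $G$ in a grid of polynomial radius $w\ge w_0$, with $v$ at the center.

On the path that represents an edge of $G$, forbid the pair $(1,1)$ on one grid edge and require equality on the others. Put no constraint on unused grid edges. Unused grid vertices multiply $Z(0)$ and $Z(1)$ by the same factor, so
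$$1+\frac{Z(1)}{Z(0)}=\frac{I(G)}{I(G-v)} .$$
Deleting the vertices one at a time expresses $I(G)$ as a product of such ratios. Hence $\mathrm{GRID}$ is #P-hard.

When $\gamma=2^{-n^\delta}$, some $n$ polynomial in $w$ satisfies the condition of Theorem 1.2. Repeating Algorithm 2 and taking the majority answer gives $\mathrm P^{\#\mathrm P}\subseteq\mathrm{BPP}^{\mathrm{NP}}$. The collapse follows from Fact F.5. ∎

## F Useful facts

**Fact F.1 (Weyl's integration formula).** A Haar-random element of $U(4)$ can be written as $U\,\mathrm{diag}(\omega)U^\dagger$, with $U$ Haar-random and independent of $\omega$. The density of $\omega$ with respect to uniform phases is $\frac1{24}\prod_{j<l}|\omega_j-\omega_l|^2\le2^{12}$.

**Fact F.2 (Hardy–Littlewood).** Let $b\ge0$ be a function on directions with mean $\bar b$. The set of directions $v$ such that $b$ has average above $\theta$ on some cap centered at $v$ has measure at most $9\bar b/\theta$. The constant comes from the Vitali covering lemma, since tripling a radius multiplies the measure by at most 9.

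**Fact F.3 [Sto83].** The probability that a given randomized polynomial time algorithm outputs a given string can be estimated within a factor of two, with failure probability $2^{-M}$, in randomized time polynomial in the input length and $M$, using an NP oracle.

**Fact F.4.** Counting independent sets in planar graphs of maximum degree four is #P-hard [Vad01]. Such a graph can be embedded in polynomial time in a grid of polynomial size, with its edges drawn as internally disjoint grid paths [Val81].

**Fact F.5 [Tod91].** $\mathrm{PH}\subseteq\mathrm P^{\#\mathrm P}$. Since $\mathrm{BPP}^{\mathrm{NP}}\subseteq\Sigma_3^p$, the inclusion $\mathrm P^{\#\mathrm P}\subseteq\mathrm{BPP}^{\mathrm{NP}}$ implies $\mathrm{PH}=\Sigma_3^p$.
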